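\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Holomorphic maps from Deligne-Mostow ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every dominant holomorphic map from a Deligne-Mostow
orbifold of dimension at least $2$ to an arbitrary ball quotient is a
forgetful map followed by a hypergeometric period map. In dimension at
least $3$ there are exactly four such maps besides coverings, all with
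a $3$-dimensional source. In dimension at least $5$, every
non-constant map to a ball quotient is generically immersive. The
classification does not persist for finite covers: we construct a
fibration of a compact $3$-ball quotient that lies in another
commensurability class.
\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to determine all dominant holomorphic maps from a
Deligne-Mostow ball quotient to another ball quotient. The source need
not be compact, the target may be the quotient by any discrete group,
and nothing is assumed about the origin of the map. It turns out that
every such map comes from forgetting points
(Theorem~\ref{thm:forget}), and that in dimension at least $3$ there
are only four of them apart from coverings (Theorem~\ref{thm:main}).

Few surjective maps between ball quotients are known. The classical
ones are the fibrations of surfaces over curves due to
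Livn\'e~\cite{livne}, and the maps between surfaces due to Mostow and
Toledo~\cite{toledo}. Deraux~\cite{deraux} viewed all of these as
forgetful maps between moduli spaces of weighted points on $\P^1$, and
searched by computer for the forgetful maps that extend to maps
between two Deligne-Mostow orbifolds. He found maps from dimension $3$
to dimension $1$; these are the first three rows of
table~\eqref{eq:table} below. His classification
\cite[Theorem~3.1 and \S4]{deraux} does not address other maps or
other targets.

The motivation comes from Siu's question~\cite{siu} whether a compact
ball quotient of dimension $m$ can map onto one of dimension $n$ when
$m>n\geq2$. Koziarz and Mok~\cite{km} proved that such a map cannot be
a submersion. Deroin and March\'e~\cite{derma} gave an example with
$(m,n)=(3,2)$, by compactifying the forgetful map
$\mathcal M_{1,3}\to\mathcal M_{1,2}$. Up to a finite cover, theirs is
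the fourth map of our list (it had been discarded in~\cite{deraux},
see Remark~\ref{rk:32}). So the four maps themselves are not new. What
we prove is that there are no others. In particular, a Deligne-Mostow
orbifold of dimension at least $4$ has no non-constant map to a ball
quotient of smaller dimension.

It is known that maps between spaces of ordered points on $\P^1$ tend
to be forgetful, see~\cite{bm},~\cite{cs}. Our targets have no modular
meaning to begin with, so we work with the monodromy representation
instead. The algebraic step, Proposition~\ref{prop:gassner}, is in the
spirit of Formanek's characterization of the Burau
representation~\cite{formanek}, and it relies on Katz's rigidity
criterion~\cite{katz}. For $PU(2,1)$, the corresponding statement
belongs to the study of mapping class group fixed points by Bronstein,
Le~Fils and Maret~\cite{blm}. The geometric step consists in
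restricting the map to the totally geodesic subballs along which
points coalesce. It limits the sets of points that can be forgotten so
severely that no computer is needed.

One would like the classification to hold up to commensurability, but
this is false. In section~\ref{sec:covers} we exhibit a compact
$3$-dimensional Deligne-Mostow orbifold, commensurable to none of the
sources in our list, that has a finite cover fibering over a
hyperbolic curve. We do not classify maps from finite covers.

\section{Background on Deligne-Mostow theory}

\subsection{Mapping class groups}

Let $N\geq4$ and $S=\{1,\dots,N\}$. We write $Q$ for the moduli space
of $N$ distinct ordered points on $\P^1$, $\T$ for its universal
cover, and $P=\pi_1(Q)$ for the pure mapping class group. For
$J\subset S$ with $|J|\geq3$ we have likewise $Q_J$, $\T_J$ and $P_J$,
and all three forgetful maps are denoted by $\pi_J$. The Dehn twist
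about a curve enclosing just the points $i$ and $j$ is denoted by
$\gamma_{ij}$; it is well defined up to conjugacy. If $D$ is a disc in
the marked sphere, $D^c$ is the complementary disc and $P(D)\subset P$
is the group of classes supported in $D$. We use the following
standard facts, see~\cite{fm}.

\begin{enumerate}[(P1)]
\item The kernel $\Pi_e$ of $P\to P_{S\setminus\{e\}}$ is the
fundamental group, based at $e$, of the sphere punctured at the other
points. It is generated by $N-1$ twists $\gamma_{ie}$ with product
$1$. The kernel of $P\to P_J$ is generated by the $\Pi_e$,
$e\notin J$.
\item $P(D)$ commutes with $P(D^c)$, and $\pi_J(P(D))=P_J(D)$. The
latter group is all of $P_J$ if $D$ misses at most one point of $J$.
\item If two discs $D$, $D'$ cover the sphere and meet in an annulus
containing $e$, then $\Pi_e\subset\langle P(D),P(D')\rangle$. This
follows from (P1) and van Kampen's theorem.
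\item The quotient of $P(D)$ by the twist about $\partial D$ is the
pure mapping class group of the sphere obtained by collapsing $D^c$ to
one marked point.
\end{enumerate}

Throughout, $\Sigma$ is the product of the symmetric groups of the
blocks of a partition of $S$, and $P^\Sigma$ is the group of mapping
classes that permute the points by an element of $\Sigma$. If $i$ and
$j$ lie in the same block, $P^\Sigma$ contains a half twist
$\alpha_{ij}$ with $\alpha_{ij}^2=\gamma_{ij}$.

\subsection{Period maps}\label{sec:periods}

The material here is from \cite{dm}, \cite{mostow86}
and~\cite{mostow88}. Let $\nu_1,\dots,\nu_N\in(0,1)$ be real numbers
whose sum $s$ is an integer, and set
$$
\theta^\nu_{ij}=1-\nu_i-\nu_j .
$$
The integrals of $\prod_k(z-x_k)^{-\nu_k}dz$ between the points $x_k$
span a space of dimension $N-2$. Their monodromy is a projective
representation $\rho_\nu$ of $P$, which preserves a Hermitian form of
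signature $(s-1,N-s-1)$. Replacing each $\nu_k$ by $1-\nu_k$ replaces
$\rho_\nu$ by its complex conjugate.

A matrix $A$ is a \emph{pseudo-reflection} if $A-1$ has rank one. When
only $x_N$ moves, the generators $\gamma_{kN}$ of $\Pi_N$ act by
unitary pseudo-reflections with determinants
$\exp(2\pi i\theta^\nu_{kN})$. Their product is the scalar
$\exp(-2\pi i\nu_N)$, as one sees by moving $x_N$ along a large
circle.

We call $\nu$ a \emph{ball tuple} if $s=2$. In that case $\rho_\nu$
takes values in $PU(N-3,1)$, and the integrals define an equivariant
local biholomorphism $w_\nu:\T\to\B^{N-3}$. The \emph{weight} of a set
of marked points, or of a disc, is the sum of the corresponding
$\nu_k$.

\begin{enumerate}[(W1)]
\item If $\theta^\nu_{ij}=0$, then $\rho_\nu(\gamma_{ij})$ is
parabolic. Otherwise it is elliptic, and the only eigenvalue other
than $1$ of its differential at a fixed point is
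$\exp(2\pi i|\theta^\nu_{ij}|)$. Its fixed set is a hyperplane if
$\theta^\nu_{ij}>0$ and a point if $\theta^\nu_{ij}<0$.
\item If $D$ has weight $<1$, the fixed set of $\rho_\nu(P(D))$ is a
subball $H_D$, possibly a point. The group $P(D^c)$ acts on it through
$\rho_{\nu'}$, where $\nu'$ is obtained by replacing the weights in
$D$ by their sum. If $D$ has weight $1$, then $\rho_\nu(P(D))$ fixes a
boundary point and preserves the horospheres centered there.
\item If $N=4$, then $w_\nu$ is the Schwarz map of the triangle with
angles $\pi|\theta^\nu_{12}|$, $\pi|\theta^\nu_{13}|$,
$\pi|\theta^\nu_{14}|$. Every hyperbolic triangle arises in this way.
\end{enumerate}

We say that a ball tuple $\nu$ is \emph{$\Sigma$-symmetric} if the
numbers $|\theta^\nu_{ij}|$ are $\Sigma$-invariant. For $N\geq5$ this
just means that $\nu$ is $\Sigma$-invariant. Indeed, if
$\nu_1\neq\nu_2$ and $|\theta^\nu_{1k}|=|\theta^\nu_{2k}|$ for all
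$k\geq3$, then $2\nu_k=\nu_3+\dots+\nu_N$ for all $k\geq 3$, so $N=4$.
If $\nu$ is $\Sigma$-symmetric, $w_\nu$ is equivariant for an
extension of $\rho_\nu$ to $P^\Sigma$; for $N=4$ this comes from the
symmetry of the triangle. Statement (W1) then holds for $\alpha_{ij}$,
with the eigenvalue $\exp(\pi i|\theta^\nu_{ij}|)$.

\subsection{The lattices}

Let $\mu$ be a $\Sigma$-invariant ball tuple with $N=m+3\geq5$. When
$\theta^\mu_{ij}>0$, put $d_{ij}=2/\theta^\mu_{ij}$ if $i$ and $j$ lie
in the same block, and $d_{ij}=1/\theta^\mu_{ij}$ otherwise. Condition
$\frac12$INT asks that all these numbers be integers.

\begin{thm}[\cite{dm}, \cite{mostow86}; see also
{\cite[\S2]{deraux}}]\label{thm:dm}
Under condition $\frac12$INT, the group
$\Gamma_{\mu,\Sigma}=\rho_\mu(P^\Sigma)$ is a lattice. It is cocompact
if and only if no set of points has weight $1$. The kernel $K$ of
$\rho_\mu$ is normally generated by the elements
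$\alpha_{ij}^{d_{ij}}$ (same block) and $\gamma_{ij}^{d_{ij}}$
(different blocks) with $\theta^\mu_{ij}>0$. The map $w_\mu$
identifies $\T/K$ with the complement in $\B^m$ of a locally finite
union of hyperplanes.
\end{thm}

The orbifold $X_{\mu,\Sigma}=\Gamma_{\mu,\Sigma}\backslash\B^m$
parametrizes, modulo $\Sigma$, the configurations in which coinciding
points have weight $<1$. The divisor $x_i=x_j$ has orbifold order
$d_{ij}$.

According to the table in~\cite{thurston}, the tuples with $N\geq6$
that satisfy $\frac12$INT for some $\Sigma$ are those with all entries
in $\frac14\Z$, those with all entries in $\frac16\Z$, and the
following nine, where exponents denote repetition:
\begin{equation}\label{eq:list}
\begin{gathered}
(3^5,1)/8,\qquad (3^6,2)/10,\qquad (6,3^4,2)/10,\qquad (5,3^5)/10,\\
(7^2,2^5)/12,\quad (9,7,2^4)/12,\quad (7^2,4,2^3)/12,\quad
(7,5,3^4)/12,\quad (5^3,3^3)/12 .
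\end{gathered}
\end{equation}
All points of weight $1/6$ must lie in one block, and so must all
points of weight $3/10$. For $N\geq 6$, the smallest admissible
$\Sigma$ permutes these points and no others.

\begin{dfn}
A \emph{ball quotient} is an orbifold $Y=\Lambda\backslash\B^n$ with
$\Lambda\subset PU(n,1)$ discrete. A \emph{map of orbifolds}
$f:\Gamma\backslash\B^m\to Y$ is given by a holomorphic map
$F:\B^m\to\B^n$, its \emph{lift}, that is equivariant for a
homomorphism $\Gamma\to\Lambda$. The \emph{rank} of $f$ is the generic
rank of $dF$. We call $f$ \emph{dominant} if its rank is $n$, and a
\emph{covering} if $F$ is biholomorphic.
\end{dfn}

\section{Every map is forgetful}

We fix $\mu,\Sigma$ satisfying $\frac12$INT, a ball quotient $Y$ of
dimension $n$, and a non-constant map of orbifolds
$f:X_{\mu,\Sigma}\to Y$ with lift $F$.

\begin{thm}\label{thm:forget}
Suppose $m\geq2$, and let $r$ be the rank of $f$.
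\begin{enumerate}[(i)]
\item There is a $\Sigma$-invariant set $J$ of exactly $r+3$ points
such that $F\circ w_\mu$ factors through $\pi_J:\T\to\T_J$.
\item If $f$ is dominant, then up to an automorphism of $\B^n$,
\begin{equation}\label{eq:form}
F\circ w_\mu=w_\nu\circ\pi_J
\end{equation}
for a $\Sigma$-symmetric ball tuple $\nu$ indexed by $J$, and
\begin{equation}\label{eq:div}
\theta^\nu_{ij}/\theta^\mu_{ij}\ \text{ is a non-zero integer
whenever } i,j\in J \text{ and }\theta^\mu_{ij}>0 .
\end{equation}
\item Conversely, for any $\Sigma$-invariant $J$ with $|J|\geq4$ and
any $\Sigma$-symmetric ball tuple $\nu$ on $J$
satisfying~\eqref{eq:div}, formula~\eqref{eq:form} defines an
equivariant holomorphic map $F$. It is the lift of a map to a ball
quotient if and only if $\rho_\nu(P_J)$ is discrete.
\end{enumerate}
\end{thm}

For $m=2$ the solutions of~\eqref{eq:div} include the maps of Livn\'e,
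Mostow and Toledo, and we do not tabulate them. For $m=3$ we have the
following four solutions, where $J$ consists of the first four or five
points and $\Sigma$ is as small as possible.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
 & \mu & \nu & \text{target}\\ \hline
F_1 & (3,3,3,3,3,1)/8 & (3,3,3,7)/8 & \text{triangle orbifold }(4,4,4)\\
F_2 & (2,2,3,3,1,1)/6 & (2,2,3,5)/6 & \text{triangle orbifold }(3,6,6)\\
F_3 & (2,2,3,3,1,1)/6 & (1,7,7,9)/12 & \text{triangle orbifold }(3,3,6)\\
F_4 & (3,3,3,3,6,2)/10 & (3,3,3,3,8)/10 & X_{\nu,S_4}
\end{array}
\end{equation}

\begin{thm}\label{thm:main}
Suppose $m\geq3$. Up to renumbering the points and composing with an
automorphism of $\B^n$, the following hold.
\begin{enumerate}[(i)]
\item If $f$ is dominant, then either $f$ is a covering, or $m=3$ and
$F$ is one of $F_1,\dots,F_4$.
\item If $n<m$, then $m=3$ and $F$ factors through $F_1$, $F_2$ or
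$F_4$.
\item If $m\geq5$, then $f$ has rank $m$, whatever $n$ is. If moreover
$n\leq m$, then $f$ is a covering.
\end{enumerate}
\end{thm}

\begin{rk}\label{rk:32}
The pair of tuples defining $F_4$ appears in
\cite[Proposition~3.5]{deraux}. It is rejected there because the
forgetful map does not preserve the locus where $S_4$ acts freely. An
equivariant map need not have this property, so with the definition
used here, $(3,2)$ must be added to the pairs of dimensions in
\cite[Theorem~3.1(i)]{deraux}. To recognize the map of~\cite{derma},
write a pointed genus one curve $(E,p_1,p_2,p_3)$ as a double cover of
$\P^1$ by means of $|p_1+p_2|$, and mark the four branch points and
the images of $p_1$ and $p_3$.
\end{rk}

\subsection{The monodromy representation}

Let $V=\C^{n+1}$, $n\geq1$, carry a Hermitian form of signature
$(n,1)$, so that $\B^n$ is the set of negative lines. When we speak of
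invariant subspaces or eigenvectors of a group $G\subset PU(n,1)$, we
mean those of its preimage in $U(n,1)$.

\begin{lem}\label{lem:linear}
\begin{enumerate}[(a)]
\item Commuting elements of $PU(n,1)$ have commuting lifts.
\item A group $G$ has no fixed point in the closed ball if and only if
it has an irreducible invariant subspace $V_G$ of dimension $\geq2$
containing negative vectors. This subspace is then unique, and hence
invariant under the normalizer of $G$.
\item If $G$ is irreducible, then a normal subgroup $H$ generated by
non-loxodromic elements is trivial or irreducible.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Each $g\in U(n,1)$ has a distinguished eigenvalue: the one with a
negative eigenvector, the one with a non-trivial Jordan block, or the
one of modulus $>1$, according to whether $g$ is elliptic, parabolic
or loxodromic. If $hgh^{-1}=cg$, comparing distinguished eigenvalues
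gives $c=1$.

(b) Suppose there is no fixed point. Invariant subspaces are
non-degenerate, since a non-zero radical would be an invariant null
line. So $V$ is an orthogonal sum of irreducible subspaces. One of
them, $V_G$, contains negative vectors, and it is not a line. Let $U$
be any invariant subspace containing negative vectors. The projection
of $V_G$ to the positive definite space $U^\perp$ is zero or
injective. In the second case $G$ is bounded on $V_G$, so it fixes a
point of the ball. Hence $V_G\subset U$, which gives uniqueness.
Conversely, if $V_G$ exists, a non-positive common eigenvector would
project to a common eigenvector in $V_G$, which is impossible.

(c) If $H$ has no fixed point in the closed ball, then $V_H=V$ by (b).
If it has fixed points in $\B^n$, they form a $G$-invariant subball,
so $H$ is trivial. Otherwise $H$ fixes exactly one boundary point,
because a non-loxodromic element fixing two boundary points fixes the
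geodesic between them pointwise. That point is then fixed by $G$, a
contradiction.
\end{proof}

\begin{dfn}
A representation $\rho:P\to PU(n,1)$ is \emph{essential} if it sends no
Dehn twist to a loxodromic element, and $\rho(\Pi_e)$ is irreducible
for every $e$.
\end{dfn}

\begin{lem}\label{lem:inherit}
Let $\rho$ be essential.
\begin{enumerate}[(a)]
\item $\rho(\gamma_{ij})\neq1$ for all $i\neq j$.
\item Let $N\geq5$, let $D$ be a disc containing $N-2$ marked points,
and suppose that $G=\rho(P(D))$ has no fixed point in the closed ball.
Then $V_G\neq V$, and the action on $V_G$ gives an essential
representation $\rho'$ for the sphere with $N-1$ marked points
obtained by collapsing $D^c$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\bar P$ be the quotient of $P$ by the normal closure of
$\gamma_{ij}$. For $N=4$ it is cyclic, so $\rho$ does not factor
through it. For $N\geq5$ it is the fundamental group of the space of
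configurations in which only $x_i$ and $x_j$ may coincide. Fixing the
other points gives a product $C\times C$ of punctured spheres in that
space, and the images of $\Pi_i$ and $\Pi_j$ in $\bar P$ come from the
two factors. So these images commute. But two irreducible groups
cannot commute, by Lemma~\ref{lem:linear}(a) and Schur's lemma.

(b) The twist about $\partial D$ is central in $P(D)$, so it is scalar
on $V_G$. Thus $\rho'$ is defined by (P4), and $V_G\neq V$ by (a).
Twists on the collapsed sphere come from twists in $P(D)$, so their
images are not loxodromic.

If $\rho'$ is not essential, then by Lemma~\ref{lem:linear}(c) it
factors through forgetting some point $e$ of the collapsed sphere. Put
$k=e$ if $e\in D$, and let $k$ be any marked point of $D$ if $e$ is
the new point. Take a disc $D_1\subset D$ containing all marked points
of $D$ except $k$. Once $e$ is forgotten, $D_1$ misses only one point
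of the collapsed sphere. By (P2), $G_1=\rho(P(D_1))$ therefore has the
same projective action on $V_G$ as $G$, so $V_{G_1}=V_G$. Since
$P(D_1^c)$ commutes with $P(D_1)$, it preserves $V_G$. By (P3) so does
$\Pi_k$, a contradiction.
\end{proof}

\begin{lem}\label{lem:chain}
If $\rho$ is essential, then $n\geq N-3$. If $n=N-3$, then every
$\rho(\gamma_{ij})$ has an eigenspace of codimension one.
\end{lem}

\begin{proof}
We use induction on $N$. The case $N=4$ follows from
Lemma~\ref{lem:inherit}(a). Let $N\geq5$, and number the points so
that $\{i,j\}=\{1,2\}$. Choose nested discs
$D_2\subset\dots\subset D_{N-2}$, where $D_k$ contains exactly the
points $1,\dots,k$, and put $G=\rho(P(D_{N-2}))$.

Suppose $G$ has no common eigenvector. Then
Lemma~\ref{lem:inherit}(b) and induction give $\dim V_G\geq N-3$. The
invariant subspace $V_G^\perp$ is neither zero nor a line. So
$n\geq N-2$, and there is nothing more to prove.

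Otherwise let $v$ be a common eigenvector. Let $U_k$ be the space of
vectors on which every lift of every element of $\rho(P(D_k))$ acts by
the same scalar as on $v$. By Lemma~\ref{lem:inherit}(a),
$$
V\supsetneq U_2\supset U_3\supset\dots\supset U_{N-2}\ni v .
$$
The space $U_k$ is invariant under $P(D_k)$, and under $P(D_k^c)$ by
Lemma~\ref{lem:linear}(a). If $U_k=U_{k-1}$, this space is invariant
under $\Pi_k$ by (P3), which is impossible. So all the inclusions are
strict, and $\dim U_2\geq N-3$. As $U_2$ is a proper eigenspace of
$\rho(\gamma_{12})$, both claims follow.
\end{proof}

\begin{prop}\label{prop:gassner}
An essential representation with $n=N-3$ is conjugate to $\rho_\nu$
for some ball tuple $\nu$, by a holomorphic or antiholomorphic
isometry of $\B^n$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:chain}, the generators $\gamma_{kN}$ of $\Pi_N$ are
represented by pseudo-reflections $A_k$. These can be taken in
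$U(n,1)$, because non-loxodromic elements of $U(n,1)$ have eigenvalues
of modulus one. Write $A_1\cdots A_{N-1}=\lambda\cdot 1$ and
$\xi_k=\det A_k$.

The matrices $A_1,\dots,A_{N-2}$ generate an irreducible group in
dimension $N-2$. So they have no common fixed vector, and the $N-2$
lines $\mathrm{Im}(A_k-1)$ span $V$ and are independent. The identity
$$
A_1\cdots A_{N-2}-1=\sum_{k=1}^{N-2}(A_k-1)A_{k+1}\cdots A_{N-2}
$$
then shows that a vector fixed by the product is fixed by each factor,
and so is zero. Thus $\lambda$ is not an eigenvalue of $A_{N-1}$, that
is, $\lambda\neq1,\xi_{N-1}$. By cyclic symmetry $\lambda\neq\xi_k$
for all $k$. We may therefore define $\nu_1,\dots,\nu_N\in(0,1)$ by
$$
\exp(-2\pi i\nu_N)=\lambda,\qquad
\exp(-2\pi i\nu_k)=\xi_k/\lambda\quad(k<N).
$$
Their sum $s$ is an integer, since $\prod\xi_k=\lambda^{N-2}$.

A pseudo-reflection is determined up to conjugacy by its determinant.
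So the $A_k$ are individually conjugate to the matrices of
section~\ref{sec:periods}, and they have the same scalar product. By
\cite[Theorem~1.1.2]{katz}, an irreducible $p$-tuple in $GL_q(\C)$
with a given scalar product is determined up to simultaneous conjugacy
by the conjugacy classes of its entries, provided that the dimensions
of their centralizers add up to $(p-2)q^2+2$. This holds here, as
$p=q+1$ and each centralizer has dimension $(q-1)^2+1$.

We may thus identify the two tuples. By irreducibility, the two
invariant Hermitian forms are proportional. For $g\in P$, the element
$\rho(g)^{-1}\rho_\nu(g)$ of $PU(n,1)$ centralizes $\rho(\Pi_N)$, so
it is trivial by Lemma~\ref{lem:linear}(a). Comparing signatures gives
$s=2$ or $s=N-2$, and complex conjugation reduces the second case to
the first. Finally, when $n=1$ the identification may exchange the
disc with its exterior. We then compose it with the inversion in the
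boundary circle, which commutes with $PU(1,1)$.
\end{proof}

\subsection{Equivariant holomorphic maps}

\begin{lem}\label{lem:holo}
Let $\Phi:\T\to\B^n$ be a non-constant holomorphic map, equivariant
for $\rho:P\to PU(n,1)$, and let $G=\rho(P)$.
\begin{enumerate}[(a)]
\item No Dehn twist has loxodromic image.
\item There is no other $\rho$-equivariant map that is holomorphic or
antiholomorphic.
\item $G$ has no fixed point in the closed ball, and the image of
$\Phi$ spans $V_G$.
\item If $\rho(\Pi_e)=1$, then $\Phi$ factors through
$\T_{S\setminus\{e\}}$.
\end{enumerate}
\end{lem}

\begin{proof}
Every Dehn twist is the monodromy of a holomorphic map from a
punctured disc to $Q$. By the Schwarz lemma its image has translation
length zero, which proves (a).

A fiber $\widetilde C$ of $\T\to\T_{S\setminus\{e\}}$ is the universal
cover of a punctured sphere $C$, with deck group $\Pi_e$. Bounded
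holomorphic functions on $C$ are constant, which proves (d).

A subharmonic function on $C$ that is Lipschitz for the Poincar\'e
metric is also constant. Indeed it is $O(\log\log|t|^{-1})$ at a
puncture $t=0$, so it extends to a subharmonic function on $\P^1$. The
fibers for the various $e$ span the tangent spaces of $\T$, so there
is an $e$ for which $\Phi$ is non-constant on the general fiber
$\widetilde C$.

Let $\Phi'$ be a second map as in (b). On $\widetilde C$ both maps are
harmonic, and Lipschitz by the Schwarz lemma. The distance function is
convex on $\B^n\times\B^n$, so $d(\Phi,\Phi')$ descends to a Lipschitz
subharmonic function on $C$, and is constant. Since the curvature is
negative, the Hessian of $d$ at a pair of distinct points vanishes
only on pairs of vectors tangent to the geodesic joining them. If the
constant were positive, $d\Phi$ would therefore have real rank at most
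one on $\widetilde C$, hence rank zero. So $\Phi=\Phi'$ on the general
fiber, and (b) follows.

A fixed point in $\B^n$ would contradict (b). Suppose $G$ fixes a
boundary point, with Busemann function $b$. By (a) and (P1),
$b\circ\Phi$ descends to $C$, where it is Lipschitz and subharmonic,
hence constant. This is impossible, as $b$ is strictly
plurisubharmonic. Finally, projection to $V_G$ is an equivariant
holomorphic retraction of the ball, and by (b) composing with it does
not change $\Phi$. So the span of the image is an invariant subspace
of $V_G$, and equals $V_G$.
\end{proof}

Replace $\B^n$ by the subball spanned by the image of $\Phi$, so that
$\rho$ is irreducible. We define the \emph{support} of $\Phi$ to be
$$
J=\{e\in S:\rho(\Pi_e)\neq1\}.
$$
By (P1) we have $|J|\geq4$, and $\rho$ factors through $P_J$. The
resulting representation $\rho_J$ is essential by
Lemma~\ref{lem:linear}(c). Repeated use of Lemma~\ref{lem:holo}(d)
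shows that $\Phi$ factors through $\T_J$. If $\Phi$ is equivariant
under $P^\Sigma$, then $J$ is $\Sigma$-invariant, because conjugation
permutes the groups $\Pi_e$.

\subsection{Restriction to subballs}

In this subsection $\mu$ is any ball tuple, and $F:\B^m\to\B^n$ is a
non-constant holomorphic map with $F\circ\rho_\mu(g)=\rho(g)\circ F$
for all $g\in P$. We assume that its image spans $V$, and we write $J$
for the support of $F\circ w_\mu$.

\begin{lem}\label{lem:subball}
Let $D$ and $D'$ be disjoint discs of weight $<1$.
\begin{enumerate}[(a)]
\item If $F$ is non-constant on $H_D$, then $G=\rho(P(D^c))$ has no
fixed point in the closed ball, and $F(H_D)$ spans $V_G$.
\item If some $e\in J$ lies outside $D\cup D'$, then $F$ is
non-constant on $H_D$ or on $H_{D'}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The twist about $\partial D$ fixes $F(H_D)$ pointwise, so it is
scalar on the span $W$ of this set. Lemma~\ref{lem:holo}, applied to
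$F\circ w_{\nu'}$ with $\nu'$ the contracted tuple of (W2), shows that
$G$ is irreducible on $W$. Now apply Lemma~\ref{lem:linear}(b).

(b) The group $P(D')$ preserves $H_D$, so the projection to $H_D$ of a
point of $H_{D'}$ lies in $H_D\cap H_{D'}$. If $F$ were constant on
both subballs, the common value would be fixed by $P(D^c)$ and
$P(D'^c)$. By (P3) it would be fixed by the irreducible group
$\rho(\Pi_e)$.
\end{proof}

\begin{prop}\label{prop:rank}
The rank of $F$ is $|J|-3$.
\end{prop}

\begin{proof}
The rank is at least $1$ and at most $\dim\T_J=|J|-3$. We argue by
induction, and may assume $|J|\geq5$. Number five points of $J$ so
that $\mu_1\geq\dots\geq\mu_5$. Then $\mu_2+\mu_5\leq\mu_1+\mu_3$ and
$\mu_3+\mu_4\leq\mu_1+\mu_2$, and any four weights add up to less than
$2$. So both $\{2,5\}$ and $\{3,4\}$ have weight $<1$.

By Lemma~\ref{lem:subball}(b), $F$ is non-constant on $H_D$ for a disc
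$D$ enclosing one of these pairs. Apply Lemma~\ref{lem:subball}(a),
and then Lemma~\ref{lem:inherit}(b) to $\rho_J$ and $D^c$. We find
that $F(H_D)$ lies in a proper subball, and that the support of
$F|_{H_D}$ is $J$ with the pair merged. By induction, $F|_{H_D}$ has
rank $|J|-4$.

Suppose $F$ also had rank $|J|-4$. Then $dF$ would have constant rank
near a general point of $H_D$, and a neighborhood of that point would
be mapped into $F(H_D)$. The whole image would lie in a proper
subball, a contradiction.
\end{proof}

We say that $J$ \emph{splits} if it is the union of two sets of weight
$\leq1$ that have a point in common.

\begin{prop}\label{prop:split}
Every subset of $J$ with $|J|-1$ elements has weight $>1$, and $J$
does not split.
\end{prop}

\begin{proof}
Let $D$ be a disc of weight $\leq1$. By (W2) there are points
$z_k\in\B^m$ with $d(z_k,\rho_\mu(g)z_k)\to0$ for every $g\in P(D)$:
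take either a fixed point, or a sequence going to the fixed boundary
point along a geodesic. By the Schwarz lemma, any accumulation point
of $F(z_k)$ in the closed ball is fixed by $\rho(P(D))$. Since $\rho$
factors through $P_J$, the same conclusion holds whenever the points
of $J$ in $D$ have weight $\leq1$: shrink $D$ so as to exclude the
other points. The first claim now follows from (P2).

Suppose $J$ splits. Then $J=I\sqcup\{e\}\sqcup I'$, where
$I\cup\{e\}$ and $I'\cup\{e\}$ have weight $\leq1$, and $I$, $I'$ are
non-empty by the first claim. Take disjoint discs $D$ and $D'$ whose
marked points are exactly $I$ and $I'$. By the above, $\rho(P(D^c))$
and $\rho(P(D'^c))$ both have fixed points in the closed ball. This
contradicts Lemma~\ref{lem:subball}.
\end{proof}

\subsection{Descending to the ball}

We can now prove Theorem~\ref{thm:forget}. Part (i) is
Proposition~\ref{prop:rank}, with $J$ the support of $F\circ w_\mu$.

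Suppose $f$ is dominant, so that $n=|J|-3$. By
Proposition~\ref{prop:gassner}, there are a ball tuple $\nu$ and an
isometry $g$ such that $g\circ w_\nu\circ\pi_J$ is equivariant for the
same representation of $P$ as $F\circ w_\mu$. The two maps agree by
Lemma~\ref{lem:holo}(b). In particular $g$ is holomorphic, which
gives~\eqref{eq:form}. Since the representation extends to $P^\Sigma$,
the conjugacy class in $PU(n,1)$ of the image of $\gamma_{ij}$ depends
only on the $\Sigma$-orbit of $\{i,j\}$. By (W1), $\nu$ is
$\Sigma$-symmetric.

Now take any $\Sigma$-invariant $J$ and any $\Sigma$-symmetric ball
tuple $\nu$ on $J$. The map $w_\nu\circ\pi_J$ is equivariant under
$P^\Sigma$ and has open image. So it descends to $\T/K$ if and only if
the normal generators of $K$ in Theorem~\ref{thm:dm} have trivial
image. Those involving a point outside $J$ always do. For $i,j\in J$,
the condition is exactly~\eqref{eq:div}, by (W1) and its version for
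half twists. When the map descends, it extends to $\B^m$ by the
Riemann extension theorem, and the extension is equivariant. The image
of $\Gamma_{\mu,\Sigma}$ contains $\rho_\nu(P_J)$ with finite index.
This proves (ii) and (iii).\qed

\subsection{The possible supports}

From here on $m\geq3$. When a denominator is specified, we refer to
weights by their numerators.

\begin{prop}\label{prop:supports}
If $J\neq S$, then one of the following holds.
\begin{enumerate}[(a)]
\item $|J|=4$, and $F$ factors through $F_1$ or $F_2$.
\item $J$ omits a single point, which has smallest weight, and $\mu$
is one of
\begin{gather*}
(3,2^4,1)/6,\qquad (3^5,1)/8,\qquad (3^6,2)/10,\\
(6,3^4,2)/10,\qquad (7,5,3^4)/12,\qquad (5^3,3^3)/12 .
\end{gather*}
\end{enumerate}
\end{prop}

\begin{proof}
We use Proposition~\ref{prop:split}. Recall that $|J|\geq4$, and that
$J$ contains all or none of the points of weight $1/6$, and likewise
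for $3/10$.

\emph{Denominator $4$.} At most two weights differ from $1$, so $J$
contains two points of weight $1$; let $e$ be one of them. The set
$J\setminus\{e\}$ has at least three points, one of them of weight
$1$, so it has a subset of weight exactly $3$. Its total weight is at
most $6$, so $J$ splits.

\emph{Denominator $6$.} Suppose $J$ contains a point $e$ of weight
$1$. The omitted points have weight $\geq2$, so $J\setminus\{e\}$ has
weight between $7$ and $9$. Then $J$ splits as soon as
$J\setminus\{e\}$ has a subset of weight $4$ or $5$. If $e$ is the
only point of weight $1$, then $\mu=(3,2^4,1)$, and we take two $2$'s.
Otherwise $J\setminus\{e\}$ contains a $1$. We take a point of weight
$\geq4$, or a $3$ and a $1$, or else we add points of weight $\leq2$
one at a time.

So all weights in $J$ are $\geq2$. If $|J|\geq5$, they are $(2^5)$,
which splits, or $(3,2^4)$. If $|J|=4$, their total is at most $10$
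and any three add up to at least $7$. Then they are $(2,2,3,3)$, and
the omitted weights are $(1,1)$.

\emph{Denominator $8$.} If $J$ contains the $1$, it contains at most
four $3$'s and splits. This leaves $(3^4)$ and $(3^5)$.

\emph{Denominator $10$.} Here $J$ contains all the $3$'s. The sets
$(3^4)$, $(3^4,2)$ and $(3^5)$ split, which leaves $(3^6)$ and
$(6,3^4)$.

\emph{Denominator $12$.} If $\mu$ has entries equal to $2$, then $J$
contains them all; let $e$ be one of them. The set $J\setminus\{e\}$
has weight between $13$ and $18$, so it contains a $7$ or a $9$. It
therefore has a subset of weight $9$, and $J$ splits. For
$\mu=(7,5,3^4)$ or $(5^3,3^3)$, the sets $(7,3^4)$, $(5,3^4)$ and
$(5^2,3^3)$ split, and the only four-point set whose triples all have
weight $>12$ is $(5,5,5,3)$.

It remains to examine $J=(3^4)/8$, $(2,2,3,3)/6$ and $(5,5,5,3)/12$.
By Theorem~\ref{thm:dm}, the loops around the three punctures of $Q_J$
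have images under $\rho_J$ of orders dividing $(4,4,4)$, $(3,6,6)$ and
$(3,3,3)$ respectively. So the map $\T_J\to\B^n$ descends to the
complement of a discrete set in the universal cover of that triangle
orbifold, and extends across this set. In the first two cases we get
(a). In the third case the cover is $\C$, so the map would be
constant.
\end{proof}

\subsection{Solving the divisibility conditions}

We now solve~\eqref{eq:div} for the supports that remain. Call three
points \emph{light} if their $\mu$-weight is at most $1$.

\begin{lem}\label{lem:light}
If \eqref{eq:div} holds and $i,j,k\in J$ are light, then
$\theta^\nu_{ij}$ is a positive multiple of $\theta^\mu_{ij}$. In
particular $\nu_i+\nu_j\leq\mu_i+\mu_j$.
\end{lem}

\begin{proof}
The numbers $\theta^\mu_{ij},\theta^\mu_{ik},\theta^\mu_{jk}$ are
positive and their sum is at least $1$. Hence
$|\theta^\nu_{ij}|+|\theta^\nu_{ik}|+|\theta^\nu_{jk}|\geq1$. If one,
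two or three of the $\theta^\nu$ were negative, this sum would be, up
to a permutation of the indices, $1-2\nu_i$, $2\nu_i-1$ or
$2(\nu_i+\nu_j+\nu_k)-3$. Each of these is less than $1$.
\end{proof}

\emph{The case $|J|=4$.} The three numbers $|\theta^\nu_{1k}|$ have
sum $<1$, and they are positive multiples of
$(\frac14,\frac14,\frac14)$ or of $(\frac13,\frac16,\frac16)$. The
solutions are $(\frac14,\frac14,\frac14)$,
$(\frac13,\frac16,\frac16)$ and, up to exchanging two points,
$(\frac13,\frac13,\frac16)$. By (W3) they give $F_1$, $F_2$ and $F_3$.

\smallskip
\emph{The case $|J|=N-1$.} We list the $\mu$-weights of $J$, and write
$\nu$ over the same denominator.
\begin{itemize}
\item $(3,2^4)/6$. Among the four points of weight $2$, each sum
$\nu_i+\nu_j$ is $2$ or $4$. Their total exceeds $6$, so all these
sums are $4$ and $\nu=(4,2^4)$. Then $\theta^\nu_{12}=0$, which is not
allowed.
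\item $(3^5)/8$. Each $\nu_i+\nu_j$ is even and different from $8$.
Since the total is $16$, each $\nu_i$ is even. So $\nu$ is $(4^3,2^2)$
or $(6,4,2^3)$ up to order, and both have a pair with sum $8$.
\item $(3^6)/10$. Symmetry gives $\theta^\nu_{ij}=1/3$, which is not a
multiple of $2/5$.
\item $(6,3^4)/10$. Symmetry and Lemma~\ref{lem:light} give
$\nu=(20-4a,a^4)$ with $a\in\{1,3\}$. So $a=3$, and we obtain $F_4$.
\item $(7,5,3^3)/12$. Lemma~\ref{lem:light} gives
$\nu_3=\nu_4=\nu_5=3$ and $\nu_2\in\{1,5\}$. So $\nu_1=10$, and
$\theta^\nu_{13}=-1/12$ is not a multiple of $1/6$.
\item $(5^3,3^2)/12$. Lemma~\ref{lem:light} gives $\nu_4+\nu_5=6$, and
$2\nu_k+6\leq16$ for $k\leq3$. So the total is at most $21$, whereas
it should be $24$.
\end{itemize}

\smallskip
\emph{The case $J=S$.} We claim that $\nu=\mu$, with one exception.
For $(2^6)/6$, $(3,2^4,1)/6$, $(3^5,1)/8$ and $(3^6,2)/10$, every pair
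lies in a light triple. Adding the inequalities of
Lemma~\ref{lem:light} shows that they are all equalities, so
$\nu=\mu$. For $(5,3^5)/10$ and $(6,3^4,2)/10$, symmetry and the lemma
give $\nu=(20-5a,a^5)$ and $\nu=(15-3a,a^4,5-a)$ respectively, with
$a\in\{1,3\}$. So $a=3$ and $\nu=\mu$.

In all other tuples, the smallest weight $a$ is either $1/4$,
occurring at least three times, or $1/6$, occurring at least twice.
Two points $i,j$ of weight $a$ lie in a light triple, and
$\theta^\mu_{ij}\geq1/2$, so $\nu_i+\nu_j=2a$. Using a third such
point in the first case, and symmetry in the second, we get
$\nu_i=a$. The lemma now gives $\nu_k\leq\mu_k$ whenever
$\mu_k\leq1-2a$. If this covers all the points, then $\nu=\mu$.
Otherwise exactly one weight exceeds $1-2a$, and we are in one of the
following situations.
\begin{itemize}
\item The denominator is $d=4$ or $6$ and the large weight is
$(d-1)/d$. By~\eqref{eq:div} the other $\nu_k$ lie in $\frac1d\Z$, so
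the remaining one does too. It is then at most $(d-1)/d$, and
$\nu=\mu$.
\item $\mu=(9,7,2^4)/12$. Then $\nu_2\in\{1,4,7\}$ and
$\nu_1=16-\nu_2<12$, so $\nu=\mu$.
\item $\mu=(7,5,3^4)/12$. Then $\nu_2\in\{1,5\}$, so either $\nu=\mu$
or $\nu=(11,1,3^4)/12$.
\end{itemize}

The last tuple does satisfy~\eqref{eq:div}, but $\rho_\nu(P)$ is not
discrete. Indeed $\nu\equiv5\mu$ modulo $\Z$, so $\rho_\nu$ is a
Galois conjugate of $\rho_\mu$ (see \cite[\S12]{dm}) and has the same
kernel. Let $D$ enclose the points $1$ and $3$. By (W2), $P(D^c)$ has
infinite image under $\rho_\mu$, and hence under $\rho_\nu$. But this
image commutes with $\rho_\nu(\gamma_{13})$, which has a unique fixed
point in the ball because $\theta^\nu_{13}<0$. So that point has
infinite stabilizer.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from Theorem~\ref{thm:forget},
Proposition~\ref{prop:supports} and the three cases above. If $n<m$,
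then $J\neq S$ by Proposition~\ref{prop:rank}. In case (a) of
Proposition~\ref{prop:supports} we are done. In case (b) the rank is
$m-1$, so $f$ is dominant and $F=F_4$. This proves (ii). If $m\geq5$,
Proposition~\ref{prop:supports} gives $J=S$, so the rank is $m$. If in
addition $n\leq m$, then $f$ is dominant and (i) applies.
\end{proof}

For the six tuples in Proposition~\ref{prop:supports}(b), we have not
determined the maps of rank $m-1$ into ball quotients of dimension
$n\geq m$. Such maps are of course not dominant.

\section{Maps from finite covers}\label{sec:covers}

Let $\mu=(2,2,2,2,7,9)/12$, $\Sigma=S_4$ and $X=X_{\mu,\Sigma}$. This
orbifold is compact, and by Theorem~\ref{thm:main} it has no
non-constant map to a ball quotient of smaller dimension. It is not
commensurable to any source in~\eqref{eq:table}: its adjoint trace
field is $\Q(\sqrt3)$, while the two compact sources there have trace
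fields $\Q(\sqrt2)$ and $\Q(\sqrt5)$, see \cite[\S12]{dm}.

\begin{thm}
Some finite cover of $X$ admits a surjective map of orbifolds onto the
hyperbolic triangle orbifold $(2,3,12)$.
\end{thm}

The idea is to evaluate, at the last marked point, a rational function
of degree $4$ that depends algebraically on the other five. Families
of rational functions of this kind are familiar from the pull-back
solutions of Garnier systems, see \cite{diarra} and~\cite{brma}.

\begin{proof}
Put $x_5=0$ and $x_6=\infty$. Record $x_1,\dots,x_4$ as the roots of
$q=a_0+a_1x+\dots+a_4x^4$, which is defined up to scaling $q$ and $x$.
The map $\B^3\to X$ ramifies with order $4$ over $a_0=0$, with order
$12$ over $a_4=0$, and with order $3$ over the discriminant. Consider
the map
$$
\Psi:\C^5\to\C^5,\qquad \Psi(p,\ell)=p^2+x\ell^3,\qquad
p=p_0+p_1x+p_2x^2,\quad \ell=\ell_0+\ell_1x .
$$
Its differential is
$(\dot p,\dot\ell)\mapsto2p\dot p+3x\ell^2\dot\ell$. So its Jacobian
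is a non-zero constant times the resultant
$\mathrm{Res}(p,x\ell^2)=\pm p_0\,\mathrm{Res}(p,\ell)^2$. In
particular $\Psi$ is generically finite. For a solution of
$\Psi(p,\ell)=q$, set
$$
R=\ell_1^3/a_4,\qquad\text{so that}\qquad 1-R=p_2^2/a_4 .
$$
The set of values of $R$ is unchanged by the two scalings. Thus $R$ is
a finitely-valued algebraic function on $X$, with non-constant
branches. Pull it back to $\B^3$. Outside an invariant hypersurface
$Z$, its branches are locally holomorphic and omit $0,1,\infty$.

\smallskip
\emph{Claim. On a small disc transverse to $Z$ at a general point
$t=0$ of a component, every branch of $R$ is meromorphic in $t$. If
its value at $t=0$ is $0$, $1$ or $\infty$, the multiplicity is
divisible by $3$, $2$ or $12$ respectively.}

\smallskip
Assume the claim for now. The group $\pi_1(\B^3\setminus Z)$ is
normally generated by small loops around $Z$, so every branch is
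single-valued on $\B^3\setminus Z$. Fix one branch. Its stabilizer
$\Gamma'$ has finite index in $\Gamma_{\mu,\Sigma}$. The induced
homomorphism from $\pi_1(\B^3\setminus Z)$ to the triangle group kills
the small loops, so it is trivial. The branch therefore lifts to a
holomorphic map $\B^3\setminus Z\to\B^1$, which extends to $\B^3$. Any
two lifts differ by a unique element of the triangle group, so the
lift is equivariant under $\Gamma'$. The resulting map is
non-constant, and it is surjective by compactness.

To prove the claim, represent the disc by a holomorphic family $q(t)$.
A branch is given by Puiseux series $(p(t),\ell(t))$, and we write $v$
for the order in $t$.

Suppose first that $(p,\ell)$ stays bounded as $t\to0$. By the formula
for the Jacobian, $\Psi$ ramifies only along $p_0=0$ and
$\mathrm{Res}(p,\ell)=0$. These hypersurfaces lie over $a_0=0$ and
over the discriminant, and above general points their ramification
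indices are $2$ and $3$. As these numbers divide $4$ and $3$, the pair
$(p,\ell)$ is holomorphic in $t$. If $a_4(0)\neq0$, the claim follows
from the formulas for $R$ and $1-R$. If $a_4(0)=0$, the limit is a
general point of the hypersurface $p_2^2+\ell_1^3=0$. Then
$\ell_1(0)\neq0$, and $R$ has a pole of order $12$.

Suppose now that $(p,\ell)$ is unbounded. Let $s>0$ be minimal such
that $t^{3s}p$ and $t^{2s}\ell$ are bounded. Their limits satisfy
$\hat p^2=-x\hat\ell^3$, so they are non-zero multiples of $x^2$ and
$x$. Thus $v(p_2)=-3s$ and $v(\ell_1)=-2s$, and these are the lowest
orders among the coefficients of $p$ and of $\ell$. With primes
denoting derivatives in $x$, we have $2p'q-pq'=\ell^2W$, where
$$
W=-p_0\ell_0+(p_1\ell_0-4p_0\ell_1)x+(3p_2\ell_0-2p_1\ell_1)x^2 .
$$
By Gauss's lemma, the coefficients of $W$ have order at least
$-3s+4s=s$. In other words,
$$
p_1=\frac{3p_2\ell_0}{2\ell_1}+O(t^{3s}),\qquad
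p_0=\frac{p_1\ell_0}{4\ell_1}+O(t^{3s}),\qquad
p_0\ell_0=O(t^s).
$$
Put $c=v(\ell_0)$. If $c\leq0$, the first two relations give
$v(p_1)=c-s$ and $v(p_0)=2c+s$, and the third forces $c=0$. If $c>0$,
then $v(p_1)>-s$ and $v(p_0)>s$. In both cases $a_0=p_0^2$ vanishes at
$t=0$. So we are above a general point of $a_0=0$, where $v(a_0)=4$
and $v(a_1)=v(a_4)=0$. The equation $a_1=2p_0p_1+\ell_0^3$ then
excludes $c>0$. Hence $s=v(p_0)=2$ and $v(R)=-12$.

It remains to see that this branch is single-valued in $t$. All
coefficients of $t^{-2}p(t^4x)$ and of $\ell(t^4x)$ have order zero.
The image of this pair under $\Psi$ is $t^{-4}q(t^4x)$, which is
holomorphic in $t$ and tends to a polynomial of degree one. A common
root of the two limit polynomials would be finite, and so would be a
double root of that polynomial, which is absurd. The Jacobian of
$\Psi$ is therefore non-zero at the limit, and the rescaled pair is
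holomorphic in $t$. This proves the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{blm} S.~Bronstein, T.~Le~Fils and A.~Maret, \emph{Pure
mapping class group fixed points in $\mathrm{PU}(2,1)$},
arXiv:2611.09874.

\bibitem{brma} S.~Bronstein and A.~Maret, \emph{Tykhyy's conjecture on
finite mapping class group orbits}, arXiv:2409.04379.

\bibitem{bm} A.~Bruno and M.~Mella, \emph{The automorphism group of
$\overline M_{0,n}$}, J. Eur. Math. Soc. \textbf{15} (2013), 949--968.

\bibitem{cs} L.~Chen and N.~Salter, \emph{Holomorphic maps between
configuration spaces of Riemann surfaces}, arXiv:2301.08333.

\bibitem{dm} P.~Deligne and G.~D. Mostow, \emph{Monodromy of
hypergeometric functions and non-lattice integral monodromy}, Publ.
Math. IH\'ES \textbf{63} (1986), 5--89.

\bibitem{deraux} M.~Deraux, \emph{Forgetful maps between
Deligne-Mostow ball quotients}, Geom. Dedicata \textbf{150} (2011),
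377--389; arXiv:0811.4286.

\bibitem{derma} B.~Deroin and J.~March\'e, \emph{Toledo invariants of
topological quantum field theories}, arXiv:2207.09952.

\bibitem{diarra} K.~Diarra, \emph{Construction et classification de
certaines solutions alg\'ebriques des syst\`emes de Garnier}, Bull.
Braz. Math. Soc. \textbf{44} (2013), 129--154.

\bibitem{fm} B.~Farb and D.~Margalit, \emph{A primer on mapping class
groups}, Princeton Univ. Press, 2012.

\bibitem{formanek} E.~Formanek, \emph{Braid group representations of
low degree}, Proc. London Math. Soc. \textbf{73} (1996), 279--322.

\bibitem{katz} N.~M. Katz, \emph{Rigid local systems}, Annals of
Mathematics Studies, vol.~139, Princeton Univ. Press, 1996.

\bibitem{km} V.~Koziarz and N.~Mok, \emph{Nonexistence of holomorphic
submersions between complex unit balls equivariant with respect to a
lattice and their generalizations}, arXiv:0804.2122.

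\bibitem{livne} R.~A. Livn\'e, \emph{On certain covers of the
universal elliptic curve}, Ph.D. thesis, Harvard University, 1981.

\bibitem{mostow86} G.~D. Mostow, \emph{Generalized Picard lattices
arising from half-integral conditions}, Publ. Math. IH\'ES \textbf{63}
(1986), 91--106.

\bibitem{mostow88} G.~D. Mostow, \emph{On discontinuous action of
monodromy groups on the complex $n$-ball}, J. Amer. Math. Soc.
\textbf{1} (1988), 555--586.

\bibitem{siu} Y.-T. Siu, \emph{Some recent results in complex manifold
theory related to vanishing theorems for the semipositive case},
Arbeitstagung Bonn 1984, Lecture Notes in Math., vol.~1111, Springer,
1985, 169--192.

\bibitem{thurston} W.~P. Thurston, \emph{Shapes of polyhedra and
triangulations of the sphere}, Geom. Topol. Monogr. \textbf{1} (1998),
511--549.

\bibitem{toledo} D.~Toledo, \emph{Maps between complex hyperbolic
surfaces}, Geom. Dedicata \textbf{97} (2003), 115--128.

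\end{thebibliography}

\end{document}
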